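\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title{A Highest Weight Theorem for All Irreducible Modules of $\gl(n)$}
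\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an arbitrary irreducible $\gl(n)$-module is determined by any nonzero subspace invariant under the Gelfand--Tsetlin subalgebra and the raising operators, and that any two such subspaces intersect. This gives a highest weight for every irreducible module, and an algebraic form of Kirillov's conjecture.
\end{abstract}

\noindent{\it Key words:} irreducible modules; Gelfand--Tsetlin subalgebra; Whittaker modules; mirabolic subalgebra

\noindent{\it 2020 Mathematics Subject Classification:} 17B10; 17B35

\section{Introduction}

The irreducible modules of $\mathfrak{sl}(2)$ were classified by Block~\cite{Bl}. Apart from the highest weight modules, they correspond to pairs consisting of a central character and an irreducible module over the differential operators on $\C^\times$. In higher rank, explicit classifications concern modules on which some subalgebra acts locally finitely. The main examples include Whittaker modules~\cite{Ko,McD,MS1}, weight modules with finite multiplicities~\cite{Fe,Ma}, and Gelfand--Tsetlin modules of $\gl(n)$~\cite{DFO}. The irreducible Gelfand--Tsetlin modules were described in~\cite{FGR} in the generic case and in~\cite{KTWWY,We} in general. All irreducible weight modules of $\mathfrak{sl}(3)$ were classified only recently~\cite{GHN}.

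The model for such results is the theorem of the highest weight. It says that an irreducible highest weight module has a smallest nonzero submodule over the Borel subalgebra, and that this submodule determines the module. We show that for $\gl(n)$ a theorem of this kind holds for \emph{every} irreducible module, once the Cartan subalgebra is replaced by the Gelfand--Tsetlin subalgebra $\Gamma$. Let $B$ be the algebra generated by $\Gamma$ and the raising operators $E_{j,j+1}$, and let $M$ be irreducible. Then any two nonzero $B$-submodules of $M$ have nonzero intersection, and any one of them determines $M$ up to isomorphism. No finiteness condition is imposed. In particular, $M$ need not be a weight module, and $\Gamma$ need not have an eigenvector in $M$.

The invariant that we extract from a $B$-submodule is a triple $(w,L,K)$. Here $w$ runs over a set with $n!$ elements, $L$ is an irreducible Whittaker module, and $K$ is an irreducible module over the differential operators on an explicit variety $X_w=\C^a\times(\C^\times)^b$. To each triple we attach a standard module, and we prove that every irreducible module is the socle of exactly one of them. The irreducible holonomic modules are in bijection with the triples in which $K$ is holonomic. For $n=2$ this is Block's theorem.

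The same method applies to the mirabolic subalgebra $\p$ of matrices with zero last row. Kirillov conjectured that an irreducible unitary representation of ${\rm GL}(n)$ over a local field remains irreducible on the mirabolic subgroup. This was proved in~\cite{Be,Sa,Ba}. We obtain the algebraic counterpart for all irreducible $\gl(n)$-modules: every operator commuting with $\p$ is a scalar.

Several of our tools are borrowed. Splitting off a Weyl algebra by inverting a root vector goes back to Gelfand and Kirillov~\cite{GK}, and is a case of the inverse Hamiltonian reduction of~\cite{KPW}. Treating the columns of a matrix one at a time follows the theory of derivatives of Bernstein and Zelevinsky~\cite{BZ}; a categorical version appears in~\cite{Ber}. For Gelfand--Tsetlin modules our theorem is parallel to the theory of highest words in~\cite{KR}. The localization theorem~\cite{BB} also reduces irreducible modules to $D$-modules, in a different way. To our knowledge, the results on restriction to $B$ and $\p$ are new for $n\geq3$. Our classification has two limitations. It takes the irreducible $D$-modules on $X_w$ as given. Also, for non-holonomic $K$ we have no criterion, in terms of $K$ alone, for the standard module to have nonzero socle.

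Section~\ref{s3} collects the facts we need about Whittaker modules. In Section~\ref{s4} we construct a functor which makes one column of generators act as on a Whittaker module, and we compute its effect on $B$. Highest weights and standard modules are defined in Section~\ref{s5}. Section~\ref{s6} contains the main theorem and the theorem on the mirabolic subalgebra. In Section~\ref{s7} we determine the highest weights of the holonomic modules and give a criterion for being a weight module.

\section{Notation and conventions}

We work over $\C$ and fix $n\geq2$. The matrix units of $\gl(n)$ are $E_{ab}$, and $U=U(\gl(n))$. For $J\subseteq\{1,\dots,n\}$ let $\gl_J$ be the span of the $E_{ab}$ with $a,b\in J$, and let $\gl_j=\gl_{\{1,\dots,j\}}$. The center of $U(\gl_j)$ is $Z_j$. The Gelfand--Tsetlin subalgebra $\Gamma$ is generated by $Z_1,\dots,Z_n$, and
\[
B=\langle\,\Gamma,\ E_{12},\dots,E_{n-1,n}\,\rangle\subseteq U .
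\]
For $1\leq m\leq n$ we set
\[
\p_m=\Span\{E_{ab}: a<m,\ b\leq m\},\qquad \uu_m=\Span\{E_{ab}: a<b,\ b>m\}.
\]
Thus $\p=\p_n$ is the mirabolic subalgebra, $\uu_n=0$, and $\uu_1$ consists of all strictly upper triangular matrices. Let $B_m\subseteq U(\p_m)$ be the algebra generated by $Z_1,\dots,Z_{m-1}$ and the $E_{ab}\in\p_m$ with $a\leq b$. Then $B_1=\C$ and $B=B_nZ_n$.

The letter $R$ denotes an associative unital algebra of at most countable dimension. By Dixmier's lemma, the endomorphisms of an irreducible module over such an algebra are scalars. The algebra of differential operators on a smooth affine variety $X$ is $D(X)$.

Let $y=E_{ab}$ with $a\neq b$. Since $\ad y$ is locally nilpotent, the powers of $y$ form an Ore set in every subalgebra of $R\otimes U$ containing $y$. Hence $y$ acts on an irreducible $R\otimes U$-module either injectively or locally nilpotently. If $y$ is injective on $M$, then $M\subseteq M[y^{-1}]=\bigcup_k y^{-k}M$.

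We will often use Kashiwara's lemma in the following form. If the coordinates $y_1,\dots,y_k$ act locally nilpotently on a $D(\C^k)$-module, then that module is $\C[\partial_1,\dots,\partial_k]\otimes M^\circ$, where $M^\circ$ is the joint kernel of $y_1,\dots,y_k$.

\section{Whittaker modules}\label{s3}

Let $\psi$ be a character of $\uu_1$ with $\psi(E_{j,j+1})\in\{0,1\}$ for all $j$.

\begin{Definition}
An $R\otimes U$-module $M$ is \emph{$(\uu_m,\psi)$-nilpotent} if $E_{ab}-\psi(E_{ab})$ acts locally nilpotently for all $E_{ab}\in\uu_m$. We put
\[
\Wh_m(M)=\{v\in M: xv=\psi(x)v\ \text{for all}\ x\in\uu_m\}.
\]
\end{Definition}

By the PBW theorem and Engel's theorem, $M$ is $(\uu_m,\psi)$-nilpotent if and only if each vector is killed by all sufficiently long products of elements $x-\psi(x)$, $x\in\uu_m$. We have
\begin{equation}\label{norm}
[\p_m,\uu_m]\subseteq\uu_m\cap\ker\psi,
\end{equation}
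so $\Wh_m(M)$ is an $R\otimes U(\p_m)$-module.

A \emph{Whittaker module of type $\psi$} is a $(\uu_1,\psi)$-nilpotent $U$-module. Let $\mathfrak l$ be the block diagonal subalgebra whose blocks end at $n$ and at the indices $j$ with $\psi(E_{j,j+1})=0$. We call these indices, including $n$, the \emph{breaks} of $\psi$.

\begin{Theorem}[\cite{Ko,McD,MS1}]\label{whit}\leavevmode
\begin{itemize}
\item[(i)] For each character of the center of $U(\mathfrak l)$ there is a unique irreducible Whittaker $\mathfrak l$-module of type $\psi$ with that central character. The module parabolically induced from it has a unique irreducible quotient. Each irreducible Whittaker module $L$ of type $\psi$ is obtained in this way from exactly one character, and $\dim\Wh_1(L)=1$.
\item[(ii)] A finitely generated Whittaker module with a central character has finite length.
\end{itemize}
\end{Theorem}

\begin{Remark}\label{breaks}
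By the Harish-Chandra isomorphism, the character in (i) is a collection of multisets, one for each block. If $j$ is a break, then $Z_j$ acts on the line $\Wh_1(L)$ by the character whose multiset is the union, up to fixed shifts, of the multisets of the blocks in $\gl_j$. Taking successive differences, we see that these characters of the $Z_j$ determine $L$.
\end{Remark}

\section{The reduction functor}\label{s4}

In this section we fix $1\leq i<m\leq n$ and assume $\psi(E_{m-1,m})=1$. For $a<m$ set
\[
y_a=E_{am},\qquad \partial_a=y_i^{-1}E_{ia}\in U':=U[y_i^{-1}].
\]
A direct computation gives $[y_a,y_b]=[\partial_a,\partial_b]=0$ and $[\partial_a,y_b]=\delta_{ab}$. So these elements and $y_i^{-1}$ generate a subalgebra
\[
\cD\cong D(Y),\qquad Y=\{y\in\C^{m-1}: y_i\neq0\}.
\]
Let $C$ be the centralizer of $\cD$ in $U'$. Let $S\subseteq{\rm GL}(m-1)$ be the group of matrices that differ from the identity only in row $i$. Its Lie algebra is spanned by the $E_{ia}=y_i\partial_a$. The adjoint action of $S$ extends to $U'$ and induces a simply transitive action on $Y$.

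\begin{Lemma}\label{split}
Multiplication gives an isomorphism $\cD\otimes C\cong U'$.
\end{Lemma}

\begin{proof}
The derivations $-\ad y_a$ of $U'$ commute, are locally nilpotent, and send $\partial_b$ to $\delta_{ab}$. By the Taylor lemma~\cite[Section~4.7]{Di}, $U'$ is free over the centralizer $U''$ of $y_1,\dots,y_{m-1}$, with the monomials in the $\partial_a$ as a basis. Now $U''$ is an $S$-equivariant $\C[Y]$-module, and $Y$ is a principal homogeneous space for $S$. Hence $U''=\C[Y]\otimes(U'')^S$. Since $S$ is connected, $(U'')^S=C$.
\end{proof}

\begin{Notation}\leavevmode
\begin{itemize}
\item[(i)] $D_{m,i}\cong D(\C^\times\times\C^{m-1-i})$ is the subalgebra of $\cD$ generated by $y_i^{-1}$ and the $y_a,\partial_a$ with $a\geq i$.
\item[(ii)] $\Delta=\cD/\sum_a\cD(y_a-\delta_{ai})$, with generator $\one$, and $\Delta_0=\C[\partial_1,\dots,\partial_{i-1}]$.
\item[(iii)] $\mathcal C$ is the category of $R\otimes U$-modules on which $y_1,\dots,y_{i-1}$ act locally nilpotently and $y_i$ acts bijectively.
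\item[(iv)] For $M\in\mathcal C$, the joint kernel of $y_1,\dots,y_{i-1}$ is $M^\circ$. It is an $R\otimes D_{m,i}\otimes C$-module, and $M=\Delta_0\otimes M^\circ$.
\end{itemize}
\end{Notation}

\begin{Definition}
For $M\in\mathcal C$ let $T_{m,i}M=\Delta\otimes M^\circ$. Here $U\subseteq\cD\otimes C$ acts factor by factor, and $R\otimes D_{m,i}$ acts on $M^\circ$. We then twist the action of $U$ by renumbering the indices $1,\dots,m-1$, so that $i$ becomes $m-1$ and the others keep their order. The result is a module over $(R\otimes D_{m,i})\otimes U$.
\end{Definition}

The renumbering preserves $\uu_m$ and $\psi|_{\uu_m}$. Statements about $T=T_{m,i}$ use the new numbering, while computations inside $U'$ use the old one.

\begin{Proposition}\label{equiv}\leavevmode
\begin{itemize}
\item[(i)] $T$ is an equivalence between $\mathcal C$ and the category of $(R\otimes D_{m,i})\otimes U$-modules on which all $E_{am}-\psi(E_{am})$, $a<m$, act locally nilpotently.
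\item[(ii)] $M\in\mathcal C$ is $(\uu_m,\psi)$-nilpotent if and only if $TM$ is $(\uu_{m-1},\psi)$-nilpotent.
\item[(iii)] For $M\in\mathcal C$ the space $\Wh_m(M)$ is $\cD$-stable, and $\Wh_{m-1}(TM)=\one\otimes(\Wh_m(M)\cap M^\circ)$.
\end{itemize}
\end{Proposition}

\begin{proof}
In the old numbering, the second category in (i) is defined by the local nilpotency of all $y_a-\delta_{ai}$. So $y_i$ is invertible on its objects. By Lemma~\ref{split} and Kashiwara's lemma, both categories are equivalent to the category of $R\otimes D_{m,i}\otimes C$-modules, and $T$ is the composite equivalence.

Let $J_k$ be the left ideal of $U'$ generated by the products of $k$ elements $x-\psi(x)$, $x\in\uu_m$. By~\eqref{norm}, the span of these products is stable under $\ad\p_m$. Hence $J_k$ is stable under right multiplication by $\p_m$. It is also stable under right multiplication by $y_i^{-1}$, because $uy_i^{-1}=\sum_{l\geq0}y_i^{-l-1}(\ad y_i)^l(u)$. Thus $J_k$ is a $\cD$-subbimodule of $\cD\otimes C$. As $\cD$ is central simple, $J_k=\cD\otimes J_k'$ for some $J_k'\subseteq C$.

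Let $V_k\subseteq M^\circ$ be the subspace killed by $J_k'$. The subspaces killed by $J_k$ in $M$ and in $TM$ are $\Delta_0\otimes V_k$ and $\Delta\otimes V_k$. So each of the two modules is $(\uu_m,\psi)$-nilpotent exactly when $M^\circ=\bigcup_kV_k$. Together with (i) this gives (ii). For $k=1$ we get (iii), since the joint kernel of the $y_a-\delta_{ai}$ in $\Delta$ is $\C\one$.
\end{proof}

The next lemma is where the Gelfand--Tsetlin subalgebra enters. After the renumbering, some generators of $B_{m-1}$ are lower triangular in the old numbering. Nevertheless their action can be expressed through $B_m$.

\begin{Lemma}\label{key}
Identify $\one\otimes M^\circ\subseteq TM$ with $M^\circ\subseteq M$. Every element of $D_{m,i}\otimes B_{m-1}$ acts on this space as an element of $B_m[y_i^{-1}]$ which does not depend on $M$. The same holds for $D_{m,i}\otimes U(\p_{m-1})$ and $U(\p_m)[y_i^{-1}]$.
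\end{Lemma}

\begin{proof}
We have $D_{m,i}\subseteq B_m[y_i^{-1}]$, because $E_{ia}\in B_m$ for $a\geq i$. Put $I=\{1,\dots,m-1\}\setminus\{i\}$. In the old numbering, $\p_{m-1}$ is spanned by the $E_{ab}$ and $E_{ai}$ with $a,b\in I$. The algebra $B_{m-1}$ is generated by those $E_{ab}$ with $a\leq b$, all the $E_{ai}$, and the centers of the $U(\gl_J)$ for initial segments $J$ of $I$.

Write $x\equiv c$ if $x-c$ lies in the left ideal of $U'$ generated by the $y_a-\delta_{ai}$. If $c\in C$ and $x\equiv c$, then $x(\one\otimes v)=\one\otimes cv$. An element lies in $C$ if it commutes with all $y_d$ and $E_{id}$, $d<m$. We treat the three kinds of generators in turn.

(a) For $a,b\in I$ let $c_{ab}=E_{ab}-y_i^{-1}E_{ib}y_a$. Its two terms have the same commutator $\delta_{bd}y_a$ with $y_d$. Applying $\ad E_{id}$ to either term gives $\delta_{ad}E_{ib}$. So $c_{ab}\in C$, and clearly $c_{ab}\equiv E_{ab}$. If $a\leq b$ and $b>i$, then $c_{ab}\in B_m[y_i^{-1}]$. If $a<i$, then $c_{ab}$ acts on $M^\circ$ as $E_{ab}$, because $y_aM^\circ=0$. This covers the case $a\leq b<i$. It also covers the center of $U(\gl_J)$ for $J\subseteq\{1,\dots,i-1\}$.

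(b) For $a<m$ let $z_a=\sum_{b<m}E_{ab}y_b$. The element $\Omega=\sum_{b,d<m}E_{bd}E_{db}$ of $Z_{m-1}$ satisfies
\[
[\Omega,y_a]=2z_a-(m-1)y_a,
\]
so $z_a\in B_m$. For $a\in I$ put $c_{ai}=z_a-y_ay_i^{-1}z_i\in B_m[y_i^{-1}]$. From $[z_a,y_d]=y_ay_d$ and $[E_{id},z_a]=\delta_{ad}z_i$ we get $c_{ai}\in C$. Moreover,
\[
c_{ai}\equiv E_{ai}-y_a\partial_i=E_{ai}-\partial_iy_a\equiv E_{ai}.
\]

(c) It remains to treat $J=\{1,\dots,j\}\setminus\{i\}$ with $i<j<m$. Put $t_{ab}(u)=u\delta_{ab}+E_{ab}$ and consider the quantum minors
\[
t^{a_1\dots a_r}_{b_1\dots b_r}(u)=\sum_{\sigma}\operatorname{sgn}(\sigma)\,t_{a_{\sigma(1)}b_1}(u)\cdots t_{a_{\sigma(r)}b_r}(u-r+1).
\]
They are skew-symmetric in the upper and in the lower indices, and the coefficients of $t^J_J(u)$ generate the center of $U(\gl_J)$; see~\cite[Sections~1.6 and~7.1]{Mo}. The derivation $\ad E_{kl}$ replaces an upper index $l$ by $k$, and, with a minus sign, a lower index $k$ by $l$. Therefore
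\[
t(u):=t^{J,i}_{J,m}(u)=\big[t^{J,i}_{J,i}(u),\,y_i\big]
\]
has coefficients in $[Z_j,y_i]\subseteq B_m$. By skew-symmetry, $t(u)$ commutes with all $y_d$, and $[E_{id},t(u)]=\delta_{id}t(u)$. So $t(u)y_i^{-1}$ has coefficients in $C$. The last factor of each summand of $t(u)$ is one of the $y_a$. Hence $t(u)y_i^{-1}\equiv t(u)\equiv t^J_J(u)$, as required.

The statement about $\p_{m-1}$ follows from the formulas in (a) and (b).
\end{proof}

\section{Highest weights and standard modules}\label{s5}

\begin{Notation}
Let $w=(i_2,\dots,i_n)$ be a sequence of integers with $1\leq i_m\leq m$.
\begin{itemize}
\item[(i)] $\psi_w(E_{m-1,m})$ is $1$ if $i_m<m$, and $0$ if $i_m=m$.
\item[(ii)] $R_n=\C$ and $R_{m-1}=R_m\otimes D_{m,i_m}$, where $D_{m,m}=\C$.
\item[(iii)] $X_w=\prod_{m:\,i_m<m}\big(\C^\times\times\C^{m-1-i_m}\big)$, so that $R_1=D(X_w)$.
\end{itemize}
A \emph{triple} $(w,L,K)$ consists of such a sequence $w$, an irreducible Whittaker module $L$ of type $\psi_w$, and an irreducible $D(X_w)$-module $K$. The modules are taken up to isomorphism.
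\end{Notation}

\begin{Definition}\label{hw}
A $U$-module $M$ has \emph{highest weight} $(w,L,K)$ if the following construction can be carried out. Put $M^{(n)}=M$. For $m=n,\dots,2$ we require that the $E_{am}$ with $a<i_m$ act locally nilpotently on the $R_m\otimes U$-module $M^{(m)}$. If $i_m<m$, we also require that $E_{i_m,m}$ acts injectively. We then put
\[
M^{(m-1)}=\begin{cases}T_{m,i_m}\big(M^{(m)}[E_{i_m,m}^{-1}]\big),& i_m<m,\\ M^{(m)},& i_m=m.\end{cases}
\]
Finally, we require $M^{(1)}\cong K\otimes L$.
\end{Definition}

By Proposition~\ref{equiv}, each $M^{(m)}$ is $(\uu_m,\psi_w)$-nilpotent. A module has at most one highest weight, since $M^{(m)}$ determines $i_m$.

\begin{Proposition}\label{exists}
Every irreducible $\gl(n)$-module $M$ has a highest weight, and all $M^{(m)}$ are irreducible.
\end{Proposition}

\begin{proof}
Suppose that $M^{(m)}$ is defined and irreducible. Let $i_m$ be the smallest $a<m$ such that $E_{am}$ acts injectively, and let $i_m=m$ if there is none. Then the requirements of Definition~\ref{hw} hold at this step. If $i_m<m$, the localization of $M^{(m)}$ is a simple object of $\mathcal C$. The target category in Proposition~\ref{equiv}(i) is closed under submodules, so $M^{(m-1)}$ is irreducible.

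We arrive at an irreducible $D(X_w)\otimes U$-module $M^{(1)}$. As a $U$-module it is a Whittaker module of type $\psi_w$ with a central character. By Theorem~\ref{whit}(ii) it contains an irreducible $U$-submodule $L$. Then $M^{(1)}=D(X_w)L$ is a sum of copies of $L$. So $M^{(1)}\cong K\otimes L$ with $K=\Hom_U(L,M^{(1)})$, and $K$ is irreducible.
\end{proof}

\begin{Definition}
Given a triple, put $\nabla^{(1)}=K\otimes L$. For $m=2,\dots,n$ put $\nabla^{(m)}=T_{m,i_m}^{-1}\nabla^{(m-1)}$ if $i_m<m$, and $\nabla^{(m)}=\nabla^{(m-1)}$ otherwise. The $U$-module $\nabla(w,L,K)=\nabla^{(n)}$ is the \emph{standard module} of the triple.
\end{Definition}

This makes sense because, by induction and Proposition~\ref{equiv}(ii), $\nabla^{(m)}$ is $(\uu_m,\psi_w)$-nilpotent.

\begin{Lemma}\label{embed}
The module $\nabla(w,L,K)$ has highest weight $(w,L,K)$, and every module of this highest weight embeds in it.
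\end{Lemma}

\begin{proof}
The first claim holds by construction. Let $M$ have the same highest weight, so that $M^{(1)}\cong\nabla^{(1)}$. If $M^{(m-1)}$ embeds in $\nabla^{(m-1)}$ and $i_m<m$, then
\[
M^{(m)}\subseteq T_{m,i_m}^{-1}M^{(m-1)}\hookrightarrow T_{m,i_m}^{-1}\nabla^{(m-1)}=\nabla^{(m)}.
\]
For $i_m=m$ there is nothing to prove.
\end{proof}

\begin{Example}
If $w=(2,3,\dots,n)$, then $X_w$ is a point and $\psi_w=0$. The standard modules are then the irreducible highest weight modules in the usual sense. For $n=2$ the only other sequence is $w=(1)$. There $U[E_{12}^{-1}]=D(\C^\times)\otimes Z_2$, and $\nabla(w,L,K)$ is $K$ with $Z_2$ acting as on $L$. These are the two families in~\cite{Bl}.
\end{Example}

\section{Classification of irreducible $\gl(n)$-modules}\label{s6}

\subsection{Submodules over $B$}

Let $M$ have highest weight $(w,L,K)$, and let $N$ be a $B$-submodule of $M$. Put $N_n=N$. Define $N_{m-1}$ to be the joint kernel of the $E_{am}$, $a<i_m$, in $N_m[E_{i_m,m}^{-1}]$ if $i_m<m$, and in $N_m$ if $i_m=m$.

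\begin{Proposition}\label{top}
Suppose $N\neq0$. Then:
\begin{itemize}
\item[(i)] $N_m$ is a nonzero $R_m\otimes B_m$-submodule of $\Wh_m(M^{(m)})$ for every $m$;
\item[(ii)] $N_1=\Wh_1(M^{(1)})\cong K$;
\item[(iii)] the isomorphism class of the $B$-module $N$ determines $(w,L,K)$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) We use descending induction on $m$. The $E_{am}$ with $a<i_m$ lie in $B_m$, commute, and act locally nilpotently. Hence $N_{m-1}\neq0$.

If $i_m=m$, then $N_{m-1}=N_m\cap\Wh_{m-1}(M^{(m)})$. This is stable under $B_m\cap U(\gl_{m-1})$, since $\gl_{m-1}$ normalizes the span of the $E_{am}$, $a<m$. In particular it is stable under $B_{m-1}$ and $Z_{m-1}$.

If $i_m<m$, then $N_{m-1}\subseteq\Wh_{m-1}(M^{(m-1)})$ by Proposition~\ref{equiv}(iii). The localization of $N_m$ is a module over $R_m\otimes B_m[E_{i_m,m}^{-1}]$. So Lemma~\ref{key} shows that $N_{m-1}$ is stable under $R_{m-1}\otimes B_{m-1}$.

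(ii) By Theorem~\ref{whit}(i), $\Wh_1(K\otimes L)\cong K$. This is irreducible over $R_1$, so it equals its nonzero submodule $N_1$.

(iii) Suppose that $i_n,\dots,i_{m+1}$ and the $R_m\otimes B_m$-module $N_m$ have been recovered from $N$. As $N_m\neq0$, the number $i_m$ is the smallest $a<m$ for which $E_{am}$ is injective on $N_m$, or $m$ if there is none. By Lemma~\ref{key}, $N_m$ then determines the $R_{m-1}\otimes B_{m-1}$-module $N_{m-1}$. Thus $N$ determines $w$ and, by (ii), $K$.

Let $j$ be a break of $\psi_w$, so that $j=n$ or $i_{j+1}=j+1$. Then $Z_j$ acts on $N_j$, and this action is determined by $N$. Indeed, $Z_n\subseteq B$, while for $j<n$ it is the restriction of the action of $Z_j\subseteq B_{j+1}$ on $N_{j+1}$. At each of the remaining steps $m\leq j$, the algebra $Z_j$ commutes with $\p_m$. So it lies in the centralizer $C$ of that step, if $i_m<m$, and it is fixed by the renumbering. Its action on $N_1=K\otimes\Wh_1(L)$ is therefore the one induced from $N_j$. By Remark~\ref{breaks}, this determines $L$.
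\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
Let $M$ be any irreducible $\gl(n)$-module.
\begin{itemize}
\item[(i)] Any two nonzero $B$-submodules of $M$ have nonzero intersection.
\item[(ii)] If a nonzero $B$-submodule of $M$ is isomorphic to a $B$-submodule of an irreducible $\gl(n)$-module $M'$, then $M\cong M'$.
\item[(iii)] The socle of each standard module is irreducible or zero, and $M$ is isomorphic to the socle of $\nabla(w,L,K)$ for exactly one triple $(w,L,K)$.
\end{itemize}
\end{Theorem}

\begin{proof}
Consider first any module with a highest weight, and let $N$, $N'$ be nonzero $B$-submodules of it. Localizations and joint kernels commute with finite intersections. So Proposition~\ref{top}(ii) gives
\[
(N\cap N')_1=N_1\cap N'_1\cong K\neq0.
\]
Hence $N\cap N'\neq0$. By Proposition~\ref{exists} this proves (i). Applied to $\nabla(w,L,K)$, it shows that a standard module has at most one irreducible submodule.

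By Lemma~\ref{embed}, $M$ embeds in the standard module of its highest weight, and so it is the socle of that module. If $M$ also embeds in a second standard module, then Proposition~\ref{top}(iii), applied to $N=M$, shows that the two triples agree. This proves (iii).

In the situation of (ii), $M$ and $M'$ have the same highest weight by Proposition~\ref{top}(iii). Both are then isomorphic to the socle of the same standard module.
\end{proof}

In particular, $M$ has at most one irreducible $B$-submodule, and if there is one, it determines $M$.

\begin{Example}
Let $M$ be an irreducible generic Gelfand--Tsetlin module, with the basis of tableaux found in~\cite{FGR}. As $\Gamma$ separates the tableaux, every $B$-submodule is spanned by tableaux. Here part (i) says that the raising operators lead from any two tableaux of $M$ to a common one.
\end{Example}

\subsection{Restriction to the mirabolic subalgebra}

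\begin{Theorem}\label{kirillov}
Let $M$ be any irreducible $\gl(n)$-module and $N$ a nonzero $\p$-submodule of $M$.
\begin{itemize}
\item[(i)] Every $\p$-homomorphism $N\to M$ is a scalar multiple of the inclusion. In particular, $\End_\p(M)=\C$.
\item[(ii)] If $M'$ is irreducible with the same central character as $M$, then every injective $\p$-homomorphism $N\to M'$ extends to an isomorphism of $\gl(n)$-modules $M\to M'$.
\end{itemize}
\end{Theorem}

\begin{proof}
Since $B\subseteq U(\p)Z_n$, the space $N$ is a $B$-submodule. So (ii) follows from (i) and Theorem~\ref{main}(ii).

Let $\varphi\colon N\to M$ be a $\p$-homomorphism. By Lemma~\ref{key}, each $N_m$ is an $R_m\otimes U(\p_m)$-module, and $\varphi$ induces homomorphisms $\varphi_m\colon N_m\to\Wh_m(M^{(m)})$ of such modules. By Proposition~\ref{top}(ii), $\varphi_1$ is an endomorphism of $K$, hence a scalar. Subtracting this scalar from $\varphi$, we may assume $\varphi_1=0$. It remains to show that $\varphi_{m-1}=0$ implies $\varphi_m=0$.

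Suppose $i=i_m<m$. In the notation of Section~\ref{s4}, $\cD\subseteq U(\p_m)[y_i^{-1}]$. So $N_m[y_i^{-1}]$ is a $\cD$-module, and by Kashiwara's lemma it is generated by $N_{m-1}$. The localization of $\varphi_m$ is $\cD$-linear and kills $N_{m-1}$, so it is zero. As $y_i$ is injective on $M^{(m)}$, we get $\varphi_m=0$.

Suppose $i_m=m$. Let $h=E_{11}+\dots+E_{m-1,m-1}$ and $\mathfrak r=\Span\{E_{ab}:a<m\leq b\}$. Let $V$ be the space of $\mathfrak r$-invariants in $M^{(m)}$. Then
\[
\Wh_{m-1}(M^{(m)})=\Wh_m(M^{(m)})\cap V,
\]
so $V\neq0$. The center of $U(\gl_{m-1}\oplus\gl_{\{m,\dots,n\}})$ contains $h$ and is finite over the Harish-Chandra image of $Z_n$. Hence $h$ has an eigenvector in $V$, say with eigenvalue $c$. This vector generates the irreducible module $M^{(m)}$. By the PBW theorem, $h$ is diagonalizable on $M^{(m)}$ with eigenvalues in $c-\mathbb Z_{\geq0}$. The same argument applies to every eigenvector in $V$, so $V$ is exactly the eigenspace for $c$.

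If $\varphi_m\neq0$, its image contains a nonzero vector killed by all $E_{am}$, $a<m$, since these act locally nilpotently. This vector lies in $V$. As $\varphi_m$ commutes with $h\in\p_m$, it is the image of a vector of $N_m\cap V=N_{m-1}$. This contradicts $\varphi_{m-1}=0$.
\end{proof}

\begin{Corollary}
An irreducible $\gl(n)$-module is indecomposable over $\p$. If it is completely reducible over $\p$, then it is irreducible over $\p$.
\end{Corollary}

\section{Holonomic modules and weight modules}\label{s7}

Fix a central character. Let $\mathcal F$ be the flag variety and $\cD_\lambda$ the corresponding sheaf of twisted differential operators, with $\lambda$ dominant. Let $X$ be smooth and affine. We call a $D(X)\otimes U$-module \emph{holonomic} if it is the module of global sections of a holonomic $\cD_X\boxtimes\cD_\lambda$-module on $X\times\mathcal F$.

By~\cite{BB}, the global sections functor is exact and sends irreducible modules to irreducible modules or to zero. So a holonomic module has finite length, and its composition factors are holonomic. Irreducible Whittaker modules are holonomic~\cite{MS2}. The following operations commute with global sections, and so preserve holonomicity by the standard theory~\cite[Chapter~3]{HTT}:
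\begin{itemize}
\item exterior tensor product with a holonomic $D$-module;
\item localization at a function on $X$, and twisting by the exponential of a function;
\item Fourier transform along a factor $\C$ of $X$;
\item de Rham cohomology along a factor of $X$;
\item twisting by an element of ${\rm GL}(n)$, and the shear described next.
\end{itemize}
Let a connected algebraic subgroup $G\subseteq{\rm GL}(n)$ be a factor of $X$. The \emph{shear} is the transport of modules along the map $(g,x)\mapsto(g,gx)$ of $G\times\mathcal F$. Up to inversion, it is the twist by the automorphism of $D(G)\otimes U$ that fixes functions, sends $u\in U$ to the function $g\mapsto\Ad(g)u$, and sends the right-invariant vector field $\xi^r$ of $\xi\in\operatorname{Lie}G$ to $\xi^r-\xi$.

\begin{Lemma}\label{loc}
Let $F$ be a holonomic $D(X)\otimes U$-module, $y$ a root vector and $t\in\C[X]$. Then $F[(y-t)^{-1}]$ is holonomic.
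\end{Lemma}

\begin{proof}
The module $\C[s]\otimes F$ over $D(\C\times X)\otimes U$ is holonomic. On it $\partial_s$ is locally nilpotent and commutes with $y-t$. So its localization at $\partial_s+y-t$ is $\C[s]\otimes F[(y-t)^{-1}]$. A shear by the root subgroup of $y$ and an exponential twist turn $\partial_s+y-t$ into $\partial_s$. The Fourier transform turns $\partial_s$ into a function. Hence this localization is holonomic, and so is the kernel of $\partial_s$ on it.
\end{proof}

\begin{Theorem}\label{hol}
If $K$ is holonomic, then $\nabla(w,L,K)$ has finite length. Taking highest weights gives a bijection between the irreducible holonomic $\gl(n)$-modules and all triples $(w,L,K)$ with $K$ holonomic.
\end{Theorem}

\begin{proof}
We first describe one step of Section~\ref{s4} geometrically, with $R=D(X)$. Let $M\in\mathcal C$. Let $e\in Y$ be the point $y_a=\delta_{ai}$, and identify $S$ with $Y$ by $s\mapsto se$. Consider $\Delta\otimes M$ as an $R\otimes D(S)\otimes U'$-module, where $R$, $D(S)\cong\cD$ and $C$ act on $M$, and the subalgebra $\cD\subseteq U'$ acts on $\Delta$. Up to renumbering it is $\Delta_0\otimes TM$. Let $P$ be its shear by $S$. Then $P$ is holonomic if and only if $TM$ is.

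The automorphism defining the shear extends to $D(S)\otimes U'$ and is trivial on $C$. Since $E_{ia}=y_i\partial_a$ are the vector fields of the action of $S$ on $Y$, on $D(S)\otimes\cD=D(S\times Y)$ it comes from the map $(s,y)\mapsto(s,sy)$. Now $\Delta\otimes M$ is the direct image of $M$ under $s\mapsto(s,e)$. So $P$ is the direct image of $M$ under the graph embedding $s\mapsto(s,se)$, compatibly with the actions of $R$ and $C$. This has two consequences.

(a) The $R\otimes U$-module $M$ is a de Rham cohomology group of $P$ along $S$. Indeed, the graph embedding followed by the projection to $Y$ is our identification of $S$ with $Y$. So if $TM$ is holonomic, then $M$ is holonomic.

(b) The module $P$ is the top local cohomology of $\C[S]\otimes M$ along the graph. The graph has equations $y_a=t_a$, where the $t_a$ are the coordinates on $S\cong Y$. Suppose that $M=M_0[y_i^{-1}]$ for an irreducible holonomic submodule $M_0$. On the local cohomology of $\C[S]\otimes(M/M_0)$ both $y_i$ and $y_i-t_i$ are locally nilpotent, while $t_i$ is invertible. So this local cohomology vanishes, and we may replace $M$ by $M_0$. Thus $P$ is a quotient of the localization of $\C[S]\otimes M_0$ at all $y_a-t_a$, which is holonomic by Lemma~\ref{loc}. As $P$ is irreducible, it is holonomic, and so is $TM$.

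Now let $K$ be holonomic. Then $K\otimes L$ is holonomic, and by (a) so is $\nabla(w,L,K)$. Hence it has finite length, and its socle is nonzero and holonomic. By Theorem~\ref{main}, the socle is irreducible of highest weight $(w,L,K)$.

Conversely, let an irreducible holonomic module have highest weight $(w,L,K)$. By (b), $K\otimes L$ is holonomic, so it is the module of global sections of an irreducible holonomic sheaf. An irreducible sheaf with nonzero global sections is determined by them. This sheaf is therefore the exterior product of $K$ with the irreducible sheaf corresponding to $L$, and $K$ is holonomic.
\end{proof}

\begin{Remark}
If $i_m<m$ for all $m$, then there is exactly one $L$ for each central character. For these $w$, Theorem~\ref{hol} parameterizes the irreducible holonomic modules by the same set of modules $K$ for all central characters, whether integral or not, regular or singular.
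\end{Remark}

We finish by identifying the weight modules. Let $M$ be irreducible of highest weight $(w,L,K)$. At a step with $i=i_m<m$, the proof of Lemma~\ref{key} gives the following identities on $\Wh_{m-1}(M^{(m-1)})$:
\[
E_{aa}=c_{aa}\quad(a<i),\qquad E_{ii}=y_i\partial_i,\qquad E_{aa}=c_{aa}+\partial_ay_a\quad(i<a<m).
\]
The $c_{aa}$ act as the diagonal generators of the next algebra $\p_{m-1}$. At a step with $i_m=m$, the sum $E_{11}+\dots+E_{m-1,m-1}$ acts on $\Wh_{m-1}(M^{(m-1)})$ by a scalar, as we saw in the proof of Theorem~\ref{kirillov}. This scalar is its eigenvalue on $\Wh_1(L)$. Substituting successively, we turn $E_{11},\dots,E_{n-1,n-1}$ into operators $\theta_1,\dots,\theta_{n-1}\in D(X_w)$. They are linear combinations of Euler operators and constants, and they depend only on $w$ and $L$.

\begin{Corollary}\label{weight}
The module $M$ is a weight module if and only if $\theta_1,\dots,\theta_{n-1}$ have a common eigenvector in $K$.
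\end{Corollary}

\begin{proof}
At step $m$ the $E_{am}$ are eigenvectors for the adjoint action of the operators in question. A suitable monomial in the $E_{am}$, $a<i_m$, takes a given nonzero vector of $\Wh_m(M^{(m)})$ to a nonzero vector of $\Wh_{m-1}(M^{(m-1)})$. In the other direction, a nonzero vector of $\Wh_{m-1}(M^{(m-1)})$ lies in $\Wh_m(M^{(m)})$, after multiplication by a power of $E_{i_m,m}$ if $i_m<m$. So one space contains a common eigenvector if and only if the other does. Finally, an irreducible module containing a weight vector is a weight module.
\end{proof}

\begin{Example}
Let $n=3$, and let $K$ be irreducible with a common eigenvector of $\theta_1,\theta_2$. For $w=(1,1)$ we have $X_w=\C^\times\times\C\times\C^\times$, with coordinates $x_1,x_2,x_3$, and
\[
\theta_1=x_1\partial_{x_1},\qquad \theta_2=\partial_{x_2}x_2+x_3\partial_{x_3}.
\]
Hence $K=x_1^\alpha x_3^\beta\,\C[x_1^{\pm1},x_3^{\pm1}]\otimes K_0$, where $K_0$ is an irreducible module over the first Weyl algebra in the variable $x_2/x_3$. For the two sequences with $\dim X_w=2$, the operators $\theta_1,\theta_2$ are the two Euler operators up to constants. For the remaining three, $\dim X_w\leq1$. In every case $K$ is holonomic. By Theorem~\ref{hol} and Corollary~\ref{weight}, these triples are in bijection with the irreducible weight modules of $\gl(3)$. This is another parameterization of the modules classified in~\cite{GHN}.
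\end{Example}

\end{document}
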